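\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}

\begin{document}

\title{On spin model subfactors of finite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a complex Hadamard matrix whose spin model subfactor has finite depth is equivalent to a matrix of roots of unity, and that the order of these roots divides the global index. If the size of the matrix is a prime $p$, they are $p^{\text{th}}$ roots of unity. As a consequence we determine all spin models of finite depth and index $6$, $7$, $11$, $13$ or $17$, and all circulant ones of prime index.
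\end{abstract}

\section{Introduction}

One of the oldest constructions of subfactors starts from a complex Hadamard matrix, that is, an $n\times n$ matrix $H$ with unimodular entries and orthogonal rows. Popa \cite{Pop83} observed that the diagonal matrices and their conjugates by $H$ form a commuting square. Iterating Jones' basic construction then produces a hyperfinite subfactor of index $n$, the \emph{spin model subfactor} of $H$ (see \cite{JS97}). The Fourier matrix $F_n$ gives the crossed product by a cyclic group. For most other matrices the standard invariant is very hard to compute \cite{Jon99}, and it is difficult even to decide whether the principal graph is finite. When it is, we say that $H$ has \emph{finite depth}.

The first interesting case is $n=4$, where up to equivalence every complex Hadamard matrix has the form
\begin{equation}\label{eq:four}
\begin{pmatrix}1&1&1&1\\1&q&-1&-q\\1&-1&1&-1\\1&-q&-1&q\end{pmatrix},\qquad |q|=1.
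\end{equation}
Here the depth is finite exactly when $q$ is a root of unity \cite{BaN07,Bur15}. The same behaviour was found for twisted tensor products of Fourier matrices, whose subfactors Burstein \cite{Bur15} described in terms of groups (see also \cite{BB15}). Matrices of roots of unity are known as \emph{Butson matrices}, and these examples raise a natural problem:
\begin{center}
\emph{Is every complex Hadamard matrix of finite depth equivalent to a Butson matrix?}
\end{center}
For $n\leq5$ the answer can be read off from Haagerup's classification \cite{Haa97}. For larger $n$ there are many matrices, isolated or in families, with no known group-like description.

Two general obstructions to finite depth are available. Montgomery \cite{Mon22} used the spectrum of Jones' angle operator to show that Petrescu's $7\times7$ family and the Paley matrices of type II have infinite depth. The closest work to ours is that of Bisch and Nicoara \cite{BiN26}. They show that finite depth forces a certain unitary built from $H$ to have finite order, and they derive arithmetic restrictions from this. In particular they recover the necessity of the condition on $q$ in \eqref{eq:four}. They also prove that there are finitely many dephased matrices of given size and bounded depth. As far as we know, these spectral criteria have not decided the problem above.

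We answer it affirmatively, with a sharp bound. If $H$ has finite depth and its subfactor has global index $D$, we show (Thm.~\ref{thm:main}) that
\begin{equation}\label{eq:main}
\left(\frac{H_{ia}H_{jb}}{H_{ja}H_{ib}}\right)^{D}=1\qquad\text{for all } i,j,a,b.
\end{equation}

\subsubsection*{A determinant argument}

Following Banica, we replace the subfactor by a Hopf algebra $A$ that acts on $E=\CC^n$. Each $A$-module $X$ gives a version of $H$ whose entries are operators on $X$, and the determinants of these operators are monomials in the entries of $H$. We prove that, up to rescaling rows and columns, the matrix of determinants depends only on the module $X\otimes E$. Every element of the Grothendieck ring that annihilates $E$ therefore gives a multiplicative relation between the entries of $H$. A suitable central idempotent gives exactly \eqref{eq:main}.

Producing roots of unity by taking determinants is a classical device. It underlies Vafa's theorem on twists \cite{Vaf88} and the bound of Etingof and Gelaki on the exponent of a Hopf algebra \cite{EG99}. Here it reaches the individual entries of $H$ because the generators of $A$ act on $E$ with rank one.

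Once \eqref{eq:main} is known, the orthogonality relations become vanishing sums of roots of unity. For $n=p$ prime we deduce that only $p^{\text{th}}$ roots of unity occur (Thm.~\ref{thm:prime}). This leaves just the Fourier matrix if $p\leq17$ or if $H$ is circulant. For larger primes we do not exclude other examples, but any such example would give a non-Desarguesian projective plane of prime order. For $n=6$ we obtain a complete classification (Thm.~\ref{thm:six}).

\subsubsection*{Summary}

Section~\ref{sec:background} recalls the Hopf algebra of a Hadamard matrix and the known facts that we need. The main theorem is deduced in Section~\ref{sec:main} from a technical lemma (Lemma~\ref{lem:key}), which is proved in Section~\ref{sec:lemma}. Neither step requires the entries of $H$ to be unimodular. Section~\ref{sec:small} contains the applications to prime order and to order six.

\section{Hadamard matrices and their Hopf algebras}\label{sec:background}

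Let $n\geq2$. An $n\times n$ matrix $H$ with entries in $\CC^\times$ is called \emph{inverse-orthogonal} if
\begin{equation}\label{eq:orth}
\sum_a \frac{H_{ia}}{H_{ja}}=n\,\delta_{ij},\qquad\text{or equivalently}\qquad \sum_i \frac{H_{ia}}{H_{ib}}=n\,\delta_{ab}.
\end{equation}
The complex Hadamard matrices are the inverse-orthogonal matrices with unimodular entries. We use $i,j,k,l$ for rows and $a,b$ for columns. Two matrices are \emph{equivalent} if they differ by permuting and rescaling rows and columns. After rescaling, we may assume that $H$ is \emph{dephased}, meaning that its first row and first column consist of $1$'s.

\begin{definition}
The \emph{cross ratios} of $H$ are the numbers $H_{ia}H_{jb}/(H_{ja}H_{ib})$. The \emph{level} of $H$ is the order, possibly infinite, of the subgroup of $\CC^\times$ that they generate.
\end{definition}

The level is invariant under equivalence. The entries of a dephased matrix are themselves cross ratios, so the level is finite exactly when $H$ is equivalent to a Butson matrix.

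\subsection{The Hopf image and the depth}

Let $E=\CC^n$ with the pointwise product. We write $\delta_a$ for its minimal idempotents and put $\tau(f):=\frac1n\sum_af(a)$. The rows $H_i$ are invertible elements of $E$, and their quotients $\xi_{ij}:=H_i/H_j$ satisfy
\[
\xi_{ik}\xi_{kj}=\xi_{ij}\qquad\text{and}\qquad \tau(\xi_{ij})=\delta_{ij}.
\]
We define rank one idempotents $P_{ij}\in\op{End}(E)$ by
\begin{equation}\label{eq:P}
P_{ij}(f):=\tau(f\xi_{ji})\,\xi_{ij},\qquad\text{so that}\qquad (P_{ij})_{ab}=\frac1n\cdot\frac{H_{ia}H_{jb}}{H_{ja}H_{ib}}.
\end{equation}

A square matrix over an algebra is \emph{magic} if each of its rows and columns consists of orthogonal idempotents with sum $1$. The relations above show that $(P_{ij})$ is magic. The universal algebra generated by the entries of an $n\times n$ magic matrix $u=(u_{ij})$ is a Hopf algebra \cite{Wan98}, with
\[
\Delta(u_{ij})=\sum_ku_{ik}\otimes u_{kj},\qquad \varepsilon(u_{ij})=\delta_{ij},\qquad S(u_{ij})=u_{ji}.
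\]

\begin{definition}\cite{BB10,BaN07}
The \emph{Hopf image} $A(H)$ is the quotient of this universal algebra by the largest Hopf ideal contained in the kernel of $u_{ij}\mapsto P_{ij}$.
\end{definition}

Thus $A(H)$ is generated by the entries of a magic matrix, still denoted $u$, and $E$ is an $A(H)$-module. Equivalent matrices have isomorphic Hopf images. The link with subfactors is the following.

\begin{theorem}\cite{Ban00,BaN07,BBS09}\label{thm:dictionary}
Let $H$ be a complex Hadamard matrix. The higher relative commutants of its spin model subfactor are the spaces of fixed vectors of the corepresentations $u^{\otimes k}$ of $A(H)$. In particular, $H$ has finite depth if and only if $A(H)$ is finite-dimensional, and the global index is then $\dim A(H)$.
\end{theorem}

The global index is the sum of the squared dimensions of the even vertices of the principal graph. Some conventions for the subfactor replace $H$ by its transpose or its complex conjugate, which affects none of our results.

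\subsection{Two integrality tests}\label{sec:tests}

Suppose that $A=A(H)$ has finite dimension $D$. The antipode satisfies $S^2=\op{id}$, so the following standard results apply.

\begin{itemize}
\item[(A1)] The algebra $A$ is semisimple. If $\Lambda\in A$ is the integral with $\varepsilon(\Lambda)=1$, then left multiplication by $\phi\in A^*$ on $A^*$ has trace $D\cdot\phi(\Lambda)$ \cite{Lar71,LR88}.
\item[(A2)] There is an $m\geq1$ such that $x_{(1)}x_{(2)}\cdots x_{(m)}=\varepsilon(x)1$ for all $x\in A$ \cite{EG99}.
\end{itemize}

All modules below are finite-dimensional. Let $K$ be the Grothendieck ring of $A$-modules. Taking characters gives a ring homomorphism $K\to A^*$, $z\mapsto\chi_z$. Since $K$ has finite rank over $\ZZ$, every $\chi_z$ satisfies a monic polynomial with integer coefficients.

The next proposition is needed only in Section~\ref{sec:small}. Its two parts are forms of the criteria of Bisch--Nicoara \cite{BiN26} and of Montgomery \cite{Mon22} respectively. We include the short proofs.

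\begin{proposition}\label{prop:tests}
Let $H$ be a complex Hadamard matrix of finite depth.
\begin{enumerate}
\item The $n^2\times n^2$ block matrix $U:=(P_{ij})$ has finite order. In particular, $\alpha(H):=\sum_{i,j}|\tau(\xi_{ij}^2)|^2$ is an algebraic integer.
\item The number $\beta(H):=\sum_{i,j,k,l}|\tau(\xi_{ij}\xi_{lk})|^4$ is an algebraic integer.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{eq:P} we have $\op{Tr}(P_{ij}P_{kl})=|\tau(\xi_{ij}\xi_{lk})|^2$. Applying (A2) to $u_{ij}$ gives $u^m=1$. Hence $U^m=1$, and $\alpha(H)=\op{Tr}(U^2)$ is a sum of roots of unity.

The map $\phi\mapsto\big(\phi(u_{ij}u_{kl})\big)_{(i,k),(j,l)}$ is a representation of the algebra $A^*$. The image of $\chi_E$ therefore has algebraic integers as eigenvalues, and the trace of its square is $\beta(H)$.
\end{proof}

\section{Roots of unity via the Grothendieck ring}\label{sec:main}

In this section and the next, unless stated otherwise, $H$ is an inverse-orthogonal matrix whose Hopf image $A$ has finite dimension $D$. To an $A$-module $X$ we attach the $n\times n$ integer matrix
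\[
N(X)_{ij}:=\dim(u_{ij}X)=\chi_X(u_{ij}).
\]
The formula for $\Delta(u_{ij})$ shows that $N$ is a ring homomorphism $K\to M_n(\ZZ)$. We extend it linearly to $K_\QQ:=K\otimes\QQ$. Let $I$ be the identity matrix and $J$ the all-ones matrix. Because $u$ is magic and each $P_{ij}$ has rank one, we have
\begin{equation}\label{eq:J}
N(E)=J\qquad\text{and}\qquad N(X)J=JN(X)=(\dim X)\,J.
\end{equation}

The following lemma is the main new ingredient. We prove it in Section~\ref{sec:lemma}.

\begin{lemma}[The technical lemma]\label{lem:key}
Let $z\in K$ satisfy $z\cdot[E]=0$. Then there are numbers $s_i,t_a\in\CC^\times$ such that
\[
\prod_kH_{ka}^{\,N(z)_{ik}}=\frac{s_i}{t_a}\qquad\text{for all } i,a.
\]
\end{lemma}

To find a useful $z$ we work with idempotents. The algebra $K_\QQ$ is semisimple: it has a positive definite form, with the simple modules as an orthonormal basis, for which multiplication by $[X]$ is adjoint to multiplication by $[X^*]$. The denominators of its central idempotents are controlled by a standard argument.

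\begin{proposition}\label{prop:denominator}
If $e$ is a central idempotent of $K_\QQ$, then $De\in K$.
\end{proposition}
\begin{proof}
Let $X$ be a simple module. The coefficient of $[X]$ in $De$ is the rational number $D\cdot(\chi_e\chi_{X^*})(\Lambda)$. By (A1), this is the trace of left multiplication by $\chi_e\chi_{X^*}$ on $A^*$. Since $\chi_e$ is an idempotent that commutes with $\chi_{X^*}$, it is also the trace of $\chi_{X^*}$ on the subspace $\chi_eA^*$. It is therefore an algebraic integer, and so an integer.
\end{proof}

\begin{theorem}\label{thm:main}
If the Hopf image of an inverse-orthogonal matrix $H$ has finite dimension $D$, then the level of $H$ divides $D$. In particular, every complex Hadamard matrix of finite depth is equivalent to a Butson matrix, and its level divides the global index.
\end{theorem}
\begin{proof}
The two-sided ideal of $K_\QQ$ generated by $[E]$ has the form $(1-e)K_\QQ$ for a central idempotent $e$, and then $e\cdot[E]=0$. By \eqref{eq:J}, the homomorphism $N$ maps this ideal into $\QQ J$. Now $z:=De$ lies in $K$ by Prop.~\ref{prop:denominator}, and it satisfies
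\[
z\cdot[E]=0\qquad\text{and}\qquad N(z)=D\cdot I-c\cdot J
\]
for some $c\in\QQ$. An off-diagonal entry shows that $c\in\ZZ$. Lemma~\ref{lem:key} then gives
\[
H_{ia}^{\,D}=s_i\cdot\Big(t_a^{-1}\prod_kH_{ka}^{\,c}\Big).
\]
The right side is a function of $i$ times a function of $a$. The $D^{\text{th}}$ power of every cross ratio is therefore $1$. The second statement follows from Thm.~\ref{thm:dictionary}.
\end{proof}

\begin{remark}
The bound is attained. The Fourier matrix $F_n$ has level $n$ and global index $n$. If $q$ is a primitive $(4r)^{\text{th}}$ root of unity, the matrix \eqref{eq:four} has level $4r$ and global index $4r$ (see \cite{Bur15}). Notice also that unimodularity is part of the conclusion: a dephased inverse-orthogonal matrix with an entry off the unit circle has an infinite-dimensional Hopf image.
\end{remark}

The first corollary is an explicit form of the finiteness theorem of \cite{BiN26}.

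\begin{corollary}
If a complex Hadamard matrix of size $n$ has a principal graph of depth at most $d$, then its level is at most $n^d$. There are at most $n^{dn^2}$ such dephased matrices.
\end{corollary}
\begin{proof}
All even vertices of the principal graph occur in a single bimodule of dimension $n^{\lfloor d/2\rfloor}$, so $D\leq n^d$. For each value of $D$, Thm.~\ref{thm:main} leaves at most $D^{(n-1)^2}$ dephased matrices.
\end{proof}

\begin{corollary}
In the torus $(\CC^\times)^{n\times n}$, the Zariski closure of the set of dephased Hadamard matrices of finite depth is a finite union of translates of subtori by torsion points. In particular, an irreducible algebraic curve that contains infinitely many of them is a monomial family $\{(H_{ia}q^{m_{ia}}):q\in\CC^\times\}$, with $m_{ia}\in\ZZ$ and $H$ a Butson matrix.
\end{corollary}
\begin{proof}
By Thm.~\ref{thm:main} the set consists of torsion points. By Laurent's theorem \cite{Lau84}, the closure of any set of torsion points has the stated form.
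\end{proof}

\section{Equivariant modules and the technical lemma}\label{sec:lemma}

The hypothesis of Lemma~\ref{lem:key} provides an isomorphism of $A$-modules $X\otimes E\cong X'\otimes E$. We first show that it can be chosen to respect the columns of $H$. Comparing columns with rows then proves the lemma.

\subsection{The algebra $E$ and its modules}

\begin{proposition}\label{prop:algebra}
The multiplication $E\otimes E\to E$ is $A$-linear. The vectors $1\in E$ and $\kappa:=\sum_a\delta_a\otimes\delta_a\in E\otimes E$ are $A$-invariant.
\end{proposition}
\begin{proof}
It suffices to check the action of the generators. The second relation in \eqref{eq:orth} gives
\[
\sum_k\xi_{ki}(a)\,\xi_{jk}(b)=n\,\delta_{ab}\,\xi_{ji}(a).
\]
It follows that, for $f,g\in E$,
\[
\sum_kP_{ik}(f)P_{kj}(g)=\sum_k\tau(f\xi_{ki})\,\tau(g\xi_{jk})\,\xi_{ij}=\tau(fg\,\xi_{ji})\,\xi_{ij}=P_{ij}(fg).
\]
Next, $P_{ij}(1)=\tau(\xi_{ji})\xi_{ij}=\delta_{ij}\cdot1$. Finally,
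\[
u_{ij}\kappa=\frac1{n^2}\sum_{k,a}\xi_{ki}(a)\,\xi_{jk}(a)\ \xi_{ik}\otimes\xi_{kj}=\frac{\delta_{ij}}n\sum_k\xi_{ik}\otimes\xi_{ki}=\delta_{ij}\,\kappa.\qedhere
\]
\end{proof}

Let $\mathcal M$ be the abelian category of $A$-modules $Y$ equipped with a right $E$-module structure for which $Y\otimes E\to Y$ is $A$-linear. For every $A$-module $X$, the free module $X\otimes E$ lies in $\mathcal M$, and restriction to $X\otimes 1$ gives
\begin{equation}\label{eq:adjunction}
\op{Hom}_{\mathcal M}(X\otimes E,Y)\cong\op{Hom}_A(X,Y).
\end{equation}

\begin{proposition}\label{prop:upgrade}
If $X\otimes E$ and $X'\otimes E$ are isomorphic as $A$-modules, then they are isomorphic in $\mathcal M$.
\end{proposition}
\begin{proof}
We begin with the usual argument for separable algebras. By \eqref{eq:adjunction} and the semisimplicity of $A$, free modules are projective in $\mathcal M$. For $Y\in\mathcal M$, the map
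\[
Y\to Y\otimes E,\qquad y\mapsto\sum_ay\delta_a\otimes\delta_a
\]
is $E$-linear, and it is $A$-linear by the invariance of $\kappa$. It splits the action map $Y\otimes E\to Y$. So every object is projective, and $\mathcal M$ is semisimple.

The form $\langle Y,Y'\rangle:=\dim\op{Hom}_{\mathcal M}(Y,Y')$ is therefore positive definite on the Grothendieck group of $\mathcal M$. Let $w:=[X\otimes E]-[X'\otimes E]$ in that group. For any $A$-module $Z$, the hypothesis and \eqref{eq:adjunction} give
\[
\langle Z\otimes E,w\rangle=\dim\op{Hom}_A(Z,X\otimes E)-\dim\op{Hom}_A(Z,X'\otimes E)=0.
\]
Taking $Z=X$ and $Z=X'$ gives $\langle w,w\rangle=0$. Hence $w=0$, and the two objects are isomorphic.
\end{proof}

\subsection{Operator-valued entries and their determinants}

For an $A$-module $X$, we define
\[
\mathbf H^X_{ia}:=\sum_kH_{ka}\,u_{ik}\big|_X\ \in\op{End}(X).
\]
For the trivial module this is the entry $H_{ia}$. In general $X=\bigoplus_ku_{ik}X$, and $\mathbf H^X_{ia}$ acts on the $k^{\text{th}}$ summand as the scalar $H_{ka}$. It is thus invertible, with
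\begin{equation}\label{eq:det}
\det\mathbf H^X_{ia}=\prod_kH_{ka}^{\,N(X)_{ik}}.
\end{equation}

We view elements of $X\otimes E$ as $X$-valued functions of the column index $a$. The generator $u_{i1}$ acts on $X\otimes E$ as $\sum_ku_{ik}\otimes P_{k1}$, which is a sum of orthogonal idempotents. Its image is $\bigoplus_ku_{ik}X\otimes\xi_{k1}$. We therefore have a linear isomorphism
\begin{equation}\label{eq:image}
X\xrightarrow{\ \sim\ }u_{i1}(X\otimes E),\qquad x\mapsto\sum_ku_{ik}x\otimes\xi_{k1}=\Big(a\mapsto H_{1a}^{-1}\,\mathbf H^X_{ia}\,x\Big).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Write $z=[X]-[X']$. Since $A$ is semisimple, the relation $z\cdot[E]=0$ says that $X\otimes E\cong X'\otimes E$ as $A$-modules. By Prop.~\ref{prop:upgrade}, there is an isomorphism $\Phi:X\otimes E\to X'\otimes E$ that is both $A$-linear and $E$-linear.

Being $E$-linear, $\Phi$ acts on functions pointwise, through linear isomorphisms $T_a:X\to X'$. Being $A$-linear, it maps $u_{i1}(X\otimes E)$ onto $u_{i1}(X'\otimes E)$. By \eqref{eq:image}, this restriction defines linear isomorphisms $S_i:X\to X'$ such that
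\[
T_a\,\mathbf H^X_{ia}=\mathbf H^{X'}_{ia}\,S_i\qquad\text{for all } i,a.
\]
Fix bases of $X$ and $X'$, and put $s_i:=\det S_i$ and $t_a:=\det T_a$. Taking determinants and using \eqref{eq:det} gives the lemma.
\end{proof}

\section{Prime order and order six}\label{sec:small}

We now combine Thm.~\ref{thm:main} with the tests of \S\ref{sec:tests}. The first consequence concerns the determinant.

\begin{proposition}\label{prop:det}
If $H$ is a dephased complex Hadamard matrix of finite depth, then $(\det H)^2/n^n$ is a root of unity. In particular, if $n$ is odd, then every prime that occurs in $n$ with odd exponent divides the level of $H$.
\end{proposition}
\begin{proof}
We let $U$ act on $n\times n$ matrices $x=(x_{jb})$. By \eqref{eq:P}, it factors as $U=\frac1n\,MFM$, where $M$ is entrywise multiplication by $H$ and $F(x)=\overline H\,x^{T}\,\overline H$. Since $\det\overline H=n^n/\det H$, we obtain
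\[
\det U=\pm\Big(\prod_{i,a}H_{ia}\Big)^2\cdot\Big(\frac{n^n}{(\det H)^2}\Big)^n.
\]
The left side is a root of unity by Prop.~\ref{prop:tests}, and so is each $H_{ia}$ by Thm.~\ref{thm:main}. This proves the first claim.

If a prime $p$ does not divide the level, then it is unramified in the field generated by the entries. For a valuation $v$ with $v(p)=1$, the number $v(\det H)=n\,v(n)/2$ must then be an integer. This proves the second claim.
\end{proof}

\subsection{When $n$ is prime}

We need a well-known fact about matrix factorizations (compare \cite{Eis80}).

\begin{lemma}\label{lem:mf}
Let $R$ be a commutative local ring with maximal ideal $\mathfrak m$, and let $x\in\mathfrak m\setminus\mathfrak m^2$ be a non-zero-divisor. If $B,C$ are square matrices over $R$ with $BC=xI$, then $\det B$ is a unit times a power of $x$.
\end{lemma}
\begin{proof}
Since $x\notin\mathfrak m^2$, one of the two matrices has a unit entry. Note that $C=xB^{-1}$ over $R[1/x]$. After invertible row and column operations, the pair $(B,C)$ therefore becomes $(1\oplus B',\,x\oplus C')$ or $(x\oplus B',\,1\oplus C')$, with $B'C'=xI$. We conclude by induction on the size.
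\end{proof}

\begin{theorem}\label{thm:prime}
A complex Hadamard matrix of prime size $p$ and finite depth is equivalent to a matrix of $p^{\text{th}}$ roots of unity.
\end{theorem}
\begin{proof}
The case $p=2$ is clear, so let $p$ be odd and $H$ dephased. By Thm.~\ref{thm:main} we can write $H_{ia}=\zeta^{f_{ia}}G_{ia}$, where $\zeta$ has order $p^h$ with $h\geq1$, and the $G_{ia}$ are roots of unity of order prime to $p$. The matrix $G$ is also dephased. Let $L$ be the field generated by its entries, and put
\[
\widehat H_{ia}:=t^{f_{ia}}G_{ia}\ \in L[t]/(t^{p^h}-1).
\]

Fix $i\neq j$ and write $\sum_a\widehat H_{ia}/\widehat H_{ja}=\sum_mc_mt^m$, with $m\in\ZZ/p^h\ZZ$. This vanishes at $t=\zeta$. The $p^h$-th cyclotomic polynomial is irreducible over $L$, so $c_m$ depends only on $m$ modulo $p^{h-1}$. The original sum has just $p$ terms. If some $c_m$ is nonzero, their exponents must therefore fill one residue class modulo $p^{h-1}$, and their coefficients must be equal. Hence one of the following holds:
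\begin{itemize}
\item[(a)] $\sum_a\widehat H_{ia}/\widehat H_{ja}=0$. In particular, setting $t=1$, the rows $G_i$ and $G_j$ are orthogonal.
\item[(b)] $G_i=G_j$, and the entries of $\xi_{ij}$ are $p^{\text{th}}$ roots of unity.
\end{itemize}
In (b) we used that the first column consists of $1$'s. The same alternative holds for pairs of columns.

Let $r$ be the rank of $G$. Then $G$ has exactly $r$ distinct rows, which are pairwise orthogonal, and exactly $r$ distinct columns. Its row space is thus the space of all vectors that are constant on each class of equal columns. We compute the $a^{\text{th}}$ diagonal entry of the orthogonal projection onto this space in two ways. The basis of distinct rows gives $r/p$. The basis of indicator vectors gives $1/s$, where $s$ is the size of the class of $a$. So $p=rs$, and $r$ is $1$ or $p$.

If $r=1$, every pair of rows satisfies (b), and the theorem follows from $H_i=\xi_{i1}$.

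Suppose that $r=p$, so that every pair satisfies (a). Choose a valuation $v$ on $\overline\QQ$ with $v(p)=1$, and let $\mathcal O$ be its valuation ring in $L$. As $p$ is unramified in $L$, it generates the maximal ideal of $\mathcal O$. The ring $R:=\mathcal O[t]/(t^{p^h}-1)$ is local with maximal ideal $\mathfrak m=(p,t-1)$, and setting $t=1$ shows that $p\notin\mathfrak m^2$. By (a), the matrix $C_{aj}:=\widehat H_{ja}^{-1}$ satisfies $\widehat HC=pI$ over $R$. Lemma~\ref{lem:mf} shows that $\det\widehat H$ is a unit times a power of $p$. Setting $t=\zeta$, we find that $v(\det H)$ is an integer. But Prop.~\ref{prop:det} gives $v(\det H)=p/2$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:prime}
Let $H$ be a complex Hadamard matrix of prime size $p$, and assume one of the following:
\begin{enumerate}
\item $p\leq17$;
\item every projective plane of order $p$ is Desarguesian;
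\item $H$ is circulant.
\end{enumerate}
Then $H$ has finite depth if and only if it is equivalent to $F_p$.
\end{corollary}
\begin{proof}
The Fourier matrix has finite depth. For the converse we apply Thm.~\ref{thm:prime}. By \cite{HKM15}, a $p\times p$ Hadamard matrix of $p^{\text{th}}$ roots of unity that is not equivalent to $F_p$ yields a non-Desarguesian plane of order $p$, and no such matrix exists for $p\leq17$. This settles the first two cases.

Now let $H_{ia}=x_{a-i}$, with indices in $\mathbb F_p$ and $p$ odd, and put $z_a:=x_a/x_{a-1}$. The cross ratios $z_a/z_0$ are $p^{\text{th}}$ roots of unity with sum $0$, so each root occurs once. Hence $z_0^p=\prod_az_a=1$, and $x_a=x_0\,e^{2\pi \mathrm i g(a)/p}$ for a function $g:\mathbb F_p\to\mathbb F_p$. Orthogonality says that $a\mapsto g(a+s)-g(a)$ is a bijection for every $s\neq0$. Every function with this property is a quadratic polynomial \cite{Glu90,Hir89,RS89}. So $g(a-i)$ is a nonzero multiple of $ia$, plus functions of $i$ alone and of $a$ alone. Thus $H$ is equivalent to $F_p$.
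\end{proof}

In particular, the non-Fourier circulant matrices of prime size found by Bj\"orck \cite{Bjo90} and by de la Harpe and Jones \cite{HJ90} all have infinite depth.

\subsection{When $n=6$}

Write $\zeta_r:=e^{2\pi\mathrm i/r}$ and $\omega:=\zeta_3$. A \emph{Di\c t\u a deformation} of $F_r\otimes F_s$ is a matrix
\[
H_{(i,j),(a,b)}=\zeta_r^{ia}\,\zeta_s^{jb}\,Q_{ib},\qquad i,a\in\ZZ/r\ZZ,\quad j,b\in\ZZ/s\ZZ,
\]
with unimodular parameters $Q_{ib}$. After rescaling rows and columns we may take $Q$, and then also $H$, to be dephased. If the parameters are roots of unity, then $H$ has finite depth \cite{Bur15,BB15}.

We call a vector of six unimodular numbers \emph{regular} if its entries split into three pairs $\{c,-c\}$ or into two triples $\{c,c\omega,c\omega^2\}$. A $6\times6$ Hadamard matrix is regular if all $\xi_{ij}$ with $i\neq j$ are. Banica, Bichon and Schlenker \cite{BBS09} proved that every regular matrix is equivalent to a Di\c t\u a deformation of $F_2\otimes F_3$ or of $F_3\otimes F_2$, or to one of the matrices of Haagerup and Tao:
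\[
\mathcal H(q)=\begin{pmatrix}1&1&1&1&1&1\\1&-1&\mathrm i&\mathrm i&-\mathrm i&-\mathrm i\\1&\mathrm i&-1&-\mathrm i&q&-q\\1&\mathrm i&-\mathrm i&-1&-q&q\\1&-\mathrm i&\bar q&-\bar q&\mathrm i&-1\\1&-\mathrm i&-\bar q&\bar q&-1&\mathrm i\end{pmatrix},\qquad
\mathcal T=\begin{pmatrix}1&1&1&1&1&1\\1&1&\omega&\omega&\omega^2&\omega^2\\1&\omega&1&\omega^2&\omega^2&\omega\\1&\omega&\omega^2&1&\omega&\omega^2\\1&\omega^2&\omega^2&\omega&1&\omega\\1&\omega^2&\omega&\omega^2&\omega&1\end{pmatrix}.
\]

By the classification of short vanishing sums \cite{CJ76}, a vector of six roots of unity with sum $0$ is either regular or \emph{exceptional}. The latter means that, up to a scalar and a permutation, it equals
\[
y:=(\zeta_5,\ \zeta_5^2,\ \zeta_5^3,\ \zeta_5^4,\ -\omega,\ -\omega^2).
\]

\begin{lemma}\label{lem:six}
A $6\times6$ Butson matrix is either regular, or all of its vectors $\xi_{ij}$ with $i\neq j$ are exceptional.
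\end{lemma}
\begin{proof}
Suppose that the quotient of two rows is exceptional. After an equivalence, these rows are $1$ and $y$. It suffices to show that $x$ and $x/y$ are exceptional for every other row $x$, since the argument can then be repeated with the rows $1$ and $x$.

For a root of unity $c$, let $c^\circ$ be its component of order prime to $5$. Applying this homomorphism to a regular vector gives a vector with sum $0$. Applying it to an exceptional vector gives one whose sum has modulus $5$. Since
\[
\Big|\sum_ax_a^\circ-\sum_a(x_a/y_a)^\circ\Big|\leq|1+\omega^2|+|1+\omega|=2,
\]
the vectors $x$ and $x/y$ are both regular or both exceptional.

Assume that both are regular, and consider the two corresponding partitions of the columns. For $a\neq b$, the order of $y_a/y_b$ is divisible by $5$, except when $\{a,b\}=\{5,6\}$, where it is $3$. There are three cases.

\emph{Both partitions consist of triples.} Each triple of the first contains two indices $a,b$ that share a triple of the second, and then $(y_a/y_b)^3=1$. This gives two disjoint such pairs, which is impossible.

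\emph{Both partitions consist of pairs.} They share no pair, as the entries of $y$ are distinct. Their union is therefore a hexagon, with colour classes $B$ and $B'$. For both $x$ and $x/y$, the product over $B$ is minus the product over $B'$. Hence $\prod_By_a=\prod_{B'}y_a$, and this number is $\pm1$ because the product of all $y_a$ is $1$. Comparing components of order $3$ puts $5$ and $6$ in the same class. The product over that class then has order $5$, a contradiction.

\emph{One partition consists of triples $B,B'$ and the other of pairs.} No $y_a/y_b$ has order $6$, so each pair has the form $(a,a')\in B\times B'$. The number $(y_a/y_{a'})^3$ is the same for all three pairs. At least one pair lies in $\{1,2,3,4\}$, so this number has order $5$. But for the pair containing the index $5$, its order is $1$ or $10$.
\end{proof}

\begin{theorem}\label{thm:six}
A $6\times6$ complex Hadamard matrix has finite depth if and only if it is equivalent to a Di\c t\u a deformation of $F_2\otimes F_3$ or of $F_3\otimes F_2$ whose parameters are roots of unity.
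\end{theorem}
\begin{proof}
Sufficiency was recalled above. Let $H$ have finite depth. By Thm.~\ref{thm:main} we may take it to be a Butson matrix. If it is equivalent to a Di\c t\u a deformation, the dephased parameters are then roots of unity. By Lemma~\ref{lem:six} and the classification of regular matrices, three other possibilities remain, and we exclude them with Prop.~\ref{prop:tests}.

If all $\xi_{ij}$ with $i\neq j$ are exceptional, then $\sum_ay_a^2=-2$ gives $|\tau(\xi_{ij}^2)|=1/3$. Thus $\alpha(H)=6+30/9=28/3$, which is not an algebraic integer.

For $\mathcal H(q)$, put $w=q^2$. The entrywise squares of the rows are
\begin{gather*}
(1,1,1,1,1,1),\qquad(1,1,-1,-1,-1,-1),\qquad(1,-1,1,-1,w,w),\\
(1,-1,-1,1,w,w),\qquad(1,-1,\bar w,\bar w,-1,1),\qquad(1,-1,\bar w,\bar w,1,-1).
\end{gather*}
Any two of these have an inner product of modulus $2$, so again $\alpha=28/3$.

For $\mathcal T$, each $\xi_{ij}\xi_{lk}$ is a vector of cube roots of unity with product $1$. The multiplicities of the three roots are thus congruent modulo $3$. Up to order they are $(2,2,2)$, $(4,1,1)$, $(3,3,0)$ or $(6,0,0)$, and so
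\[
\op{Tr}(P_{ij}P_{kl})=|\tau(\xi_{ij}\xi_{lk})|^2\in\{0,\tfrac14,1\}.
\]
Fix $i\neq j$. The level sets of the fifteen vectors $\xi_{kl}$ with $k<l$ form fifteen different pairings of the columns, and $\xi_{ji}$ is not proportional to $\xi_{ij}$. The value $1$ therefore occurs only for $(k,l)=(i,j)$. Since $\sum_{k,l}P_{kl}=6\cdot\op{id}$, the value $1/4$ occurs $20$ times. For $i=j$ we have $\op{Tr}(P_{ii}P_{kl})=\delta_{kl}$. Altogether
\[
\beta(\mathcal T)=36+30\Big(1+\frac{20}{16}\Big)=\frac{207}2,
\]
which is not an algebraic integer either.
\end{proof}

\begin{remark}
Together with Cor.~\ref{cor:prime} and the known cases $n\leq5$, this classifies the complex Hadamard matrices of finite depth for all $n\leq7$. The matrix $\mathcal T$ also shows that the converse of Thm.~\ref{thm:main} is false.
\end{remark}

\begin{question}
If $H$ has finite depth, does every prime divisor of $n$ divide its level? Prop.~\ref{prop:det} gives this for odd squarefree $n$. A positive answer would imply that the size of a real Hadamard matrix of finite depth is a power of $2$.
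\end{question}

\begin{thebibliography}{HKM15}
\small

\bibitem[Ban00]{Ban00} T.~Banica, \emph{Compact Kac algebras and commuting squares}, J. Funct. Anal. 176 (2000).

\bibitem[BB10]{BB10} T.~Banica and J.~Bichon, \emph{Hopf images and inner faithful representations}, Glasg. Math. J. 52 (2010).

\bibitem[BB15]{BB15} T.~Banica and J.~Bichon, \emph{Random walk questions for linear quantum groups}, Int. Math. Res. Not. (2015).

\bibitem[BBS09]{BBS09} T.~Banica, J.~Bichon and J.-M.~Schlenker, \emph{Representations of quantum permutation algebras}, J. Funct. Anal. 257 (2009).

\bibitem[BaN07]{BaN07} T.~Banica and R.~Nicoara, \emph{Quantum groups and Hadamard matrices}, Panamer. Math. J. 17 (2007).

\bibitem[BiN26]{BiN26} D.~Bisch and R.~Nicoara, \emph{Number-theoretic obstructions for commuting square subfactors}, arXiv:2611.40225 (2026).

\bibitem[Bj\"o90]{Bjo90} G.~Bj\"orck, \emph{Functions of modulus $1$ on $Z_n$ whose Fourier transforms have constant modulus, and ``cyclic $n$-roots''}, in: Recent Advances in Fourier Analysis and Its Applications, Kluwer, 1990.

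\bibitem[Bur15]{Bur15} R.~Burstein, \emph{Group-type subfactors and Hadamard matrices}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem[CJ76]{CJ76} J.~H.~Conway and A.~J.~Jones, \emph{Trigonometric Diophantine equations (On vanishing sums of roots of unity)}, Acta Arith. 30 (1976).

\bibitem[Eis80]{Eis80} D.~Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. 260 (1980).

\bibitem[EG99]{EG99} P.~Etingof and S.~Gelaki, \emph{On the exponent of finite-dimensional Hopf algebras}, Math. Res. Lett. 6 (1999).

\bibitem[Glu90]{Glu90} D.~Gluck, \emph{A note on permutation polynomials and finite geometries}, Discrete Math. 80 (1990).

\bibitem[Haa97]{Haa97} U.~Haagerup, \emph{Orthogonal maximal abelian $*$-subalgebras of the $n\times n$ matrices and cyclic $n$-roots}, in: Operator Algebras and Quantum Field Theory, International Press, 1997.

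\bibitem[HJ90]{HJ90} P.~de la Harpe and V.~F.~R.~Jones, \emph{Paires de sous-alg\`ebres semi-simples et graphes fortement r\'eguliers}, C. R. Acad. Sci. Paris 311 (1990).

\bibitem[Hir89]{Hir89} Y.~Hiramine, \emph{A conjecture on affine planes of prime order}, J. Combin. Theory Ser. A 52 (1989).

\bibitem[HKM15]{HKM15} M.~Hirasaka, K.-T.~Kim and Y.~Mizoguchi, \emph{Uniqueness of Butson Hadamard matrices of small degrees}, J. Discrete Algorithms 34 (2015).

\bibitem[Jon99]{Jon99} V.~F.~R.~Jones, \emph{Planar algebras, I}, arXiv:math/9909027 (1999).

\bibitem[JS97]{JS97} V.~F.~R.~Jones and V.~S.~Sunder, \emph{Introduction to Subfactors}, Cambridge University Press, 1997.

\bibitem[Lar71]{Lar71} R.~G.~Larson, \emph{Characters of Hopf algebras}, J. Algebra 17 (1971).

\bibitem[LR88]{LR88} R.~G.~Larson and D.~E.~Radford, \emph{Finite dimensional cosemisimple Hopf algebras in characteristic $0$ are semisimple}, J. Algebra 117 (1988).

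\bibitem[Lau84]{Lau84} M.~Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. 78 (1984).

\bibitem[Mon22]{Mon22} M.~Montgomery, Ph.D. thesis on spin model subfactors, Vanderbilt University, 2022.

\bibitem[Pop83]{Pop83} S.~Popa, \emph{Orthogonal pairs of $*$-subalgebras in finite von Neumann algebras}, J. Operator Theory 9 (1983).

\bibitem[RS89]{RS89} L.~R\'onyai and T.~Sz\H onyi, \emph{Planar functions over finite fields}, Combinatorica 9 (1989).

\bibitem[Vaf88]{Vaf88} C.~Vafa, \emph{Toward classification of conformal theories}, Phys. Lett. B 206 (1988).

\bibitem[Wan98]{Wan98} S.~Wang, \emph{Quantum symmetry groups of finite spaces}, Comm. Math. Phys. 195 (1998).

\end{thebibliography}

\end{document}
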